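\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand\labelenumi{\rm(\alph{enumi})}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\bP{{\mathbf P}}
\newcommand\sE{{\mathcal E}}
\newcommand\sL{{\mathcal L}}
\newcommand\Ch{{\mathsf C}}
\newcommand\pc{p_{\mathrm c}}
\newcommand\om{\omega}
\newcommand\al{\alpha}
\newcommand\La{\Lambda}
\newcommand\eps{\epsilon}
\newcommand\de{\delta}
\newcommand\oo{\infty}
\newcommand\pd{\partial}
\newcommand\sm{\setminus}
\newcommand\lra{\leftrightarrow}
\newcommand\nst{non-self-touching}

\title[Strict inequalities for site percolation]{Strict inequalities for site percolation\\ on one-ended graphs}
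\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a one-ended, quasi-transitive graph, not assumed planar, and let $H$ be obtained from $G$ by adding edges quasi-transitively. The critical probabilities of site percolation satisfy $\pc(H)<\pc(G)$ if and only if $H$ has a doubly-infinite, \nst\ path that uses an added edge and whose two tails diverge. When $H$ is the matching graph of a plane graph, divergence can always be arranged, and one recovers a theorem of Grimmett and Li.

The result is a case of a theorem on general local enhancements. It follows that the enhancement conjecture of Aizenman and Grimmett, as formulated by Balister, Bollob\'as, and Riordan, holds for site percolation on $\ZZ^d$ for every $d\ge2$, and on every one-ended, planar, quasi-transitive graph. An example shows that it is false for general periodic lattices.
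\end{abstract}
\maketitle

\section{Strict inequalities for pairs of graphs}\label{sec:1}

The critical probability $\pc(G)$ of site percolation on a graph $G$ cannot go up if edges are added to $G$, or if extra sites are opened by a local rule. This prompts two questions.
\begin{enumerate}
\item Which additions of edges lower $\pc$ strictly?
\item Which local rules do so?
\end{enumerate}

Early answers for certain periodic graphs were given by Kesten \cite[Chap.\ 10]{K82} and Menshikov \cite{Men}. Aizenman and Grimmett \cite{AG} introduced the method of enhancements, and asserted that $\pc$ is lowered by every \emph{essential} enhancement, meaning one that is able to create a doubly-infinite open path. Balister, Bollob\'as, and Riordan \cite{BBR} found a gap in the combinatorial part of the proof, and restated the assertion as a conjecture for all lattices \cite[Conj.\ 1]{BBR}. They proved it for site percolation on $\ZZ^2$ and $\ZZ^3$, and outlined proofs for the triangular lattice and for bond percolation on $\ZZ^d$. Site percolation on $\ZZ^d$ with $d\ge4$, and on general lattices, was left open.

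Question (a) has been answered for matching pairs. The \emph{matching graph} $G_*$ of a plane graph $G$ is formed by joining every two vertices that share a face. For one-ended, quasi-transitive $G$, Grimmett and Li \cite[Thm 1.2]{GL} proved that $\pc(G_*)<\pc(G)$ if and only if $G_*$ has a doubly-infinite, \nst\ (that is, induced) path using an edge not in $G$. Grimmett \cite{G24} showed subsequently that this occurs exactly when $G$, with its separating triangles emptied, is not a triangulation. Both papers rely throughout on planarity.

Our main theorem dispenses with planarity, and allows the added edges to be arbitrary. Call $(G,H)$ a \emph{quasi-transitive pair} if $G\subseteq H$ are connected, locally finite graphs with the same vertex-set, on which some group of common automorphisms acts with finitely many orbits. The edges of $H$ not in $G$ are called \emph{new}. Two infinite sets of vertices \emph{diverge} if, for each $n$, only finitely many pairs, one from each set, are within distance $n$. A doubly-infinite path is \emph{divergent} if its two tails diverge.

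\begin{theorem}\label{thm:main}
Let $(G,H)$ be a quasi-transitive pair with $G$ one-ended. Then $\pc(H)<\pc(G)$ if and only if $H$ has a divergent, doubly-infinite, \nst\ path that includes a new edge.
\end{theorem}

This is deduced from the following answer to question (b). An enhancement is \emph{strongly essential} if it is able to join two diverging open rays that lie in different clusters. We write $\theta(p,s)$ for the percolation probability when sites are open with probability $p$ and the enhancement is activated at each site with probability $s$. Precise definitions are in Section \ref{ssec:enh}.

\begin{theorem}\label{thm:enh}
Let $\sE$ be an enhancement of site percolation on a one-ended, quasi-transitive graph $G$.
\begin{enumerate}
\item If $\sE$ is strongly essential, then for each $s\in(0,1]$ there exists $\eps>0$ such that $\theta(p,s)>0$ for all $p>\pc(G)-\eps$.
\item If $\sE$ is monotone and not strongly essential, then $\theta(p,1)=0$ for all $p<\pc(G)$.
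\end{enumerate}
\end{theorem}

Divergence is no restriction for the graphs that we call \emph{tame} (Definition \ref{def:tame}). They include $\ZZ^d$ for $d\ge2$, planar graphs, matching graphs, and line graphs.

\begin{corollary}\label{cor}
Let $G$ be one-ended and quasi-transitive.
\begin{enumerate}
\item If $H$ is tame, the word `divergent' may be omitted from Theorem \ref{thm:main}.
\item If $G$ is tame, the conclusion of Theorem \ref{thm:enh}(a) holds for every essential enhancement.
\end{enumerate}
\end{corollary}

Part (a) with $H=G_*$ is the theorem of \cite{GL}. Part (b) proves \cite[Conj.\ 1]{BBR} for site percolation on $\ZZ^d$ in all dimensions $d\ge 2$ and on all planar lattices. Through line graphs, it applies also to bond percolation on any one-ended, quasi-transitive graph. For general lattices, however, divergence is needed and the conjecture is false.

\begin{theorem}\label{thm:ex}
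There exist one-ended, $\ZZ^2$-periodic graphs $G$, $H$, $G'$ as follows.
\begin{enumerate}
\item The graph $H\supseteq G$ has a doubly-infinite, \nst\ path that includes a new edge, but $\pc(H)=\pc(G)$.
\item There is a monotone enhancement of $G'$, adding sites only and essential in the sense of \cite{AG,BBR}, such that $\theta(p,1)=0$ for all $p<\pc(G')$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} fails without one-endedness. Let $G$ be the $3$-regular tree with a distinguished end, and form $H$ by joining each vertex to its sibling. Two rays descending from a pair of siblings make a divergent, \nst\ path of $H$. However, a \nst\ ray that has used a new edge must descend for ever afterwards, and so $\pc(H)=\pc(G)$.
\end{remark}

We comment next on the proof. The method of \cite{AG,BBR,GL} calls for a local surgery, near \emph{every} pivotal vertex, that makes an enhancement pivotal. We do not attempt this, and in particular we do not settle the deterministic rewiring conjecture of \cite{BBR}. A pivotal vertex is approached by a red path from the origin and a green path from far away. If these enter some nearby ball at distant points, the surgery can be done using a Menger-type theorem of \cite{AHJKW}. If not, they run side by side for a long distance, forming a hairpin. We show that hairpins account for at most half of the expected number of pivotal locations. Indeed, once the red path has been chosen canonically, the presence of its green companion is exponentially unlikely, whereas the position of the tip of the hairpin has subexponential entropy. The argument is in the spirit of Kesten's pattern theorem \cite{K63}. The use of a differential inequality, and the local deactivation of enhancements, are taken from \cite{AG}, and the red/green description from \cite{BBR}.

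Section \ref{sec:2} contains notation. Corollary \ref{cor} and Theorem \ref{thm:ex} are treated in Section \ref{sec:3}. After three lemmas in Section \ref{sec:4}, Theorems \ref{thm:main} and \ref{thm:enh} are proved in Section \ref{sec:5}. Two deferred proofs occupy Sections \ref{sec:6} and \ref{sec:7}.

\section{Notation and basic properties}\label{sec:2}

\subsection{Graphs}
Throughout, $G=(V,E)$ is connected, simple, locally finite, and one-ended, and $\Gamma$ is a group of automorphisms with finitely many orbits on $V$. Write $d(\cdot,\cdot)$ for graph-distance, $\La_n(X)=\{y:d(y,X)\le n\}$, and $\beta_n=\max_x|\La_n(x)|$. We say $G$ has \emph{exponential growth} if $\lim_n\beta_n^{1/n}>1$. The subgraph induced by $X$ is $G[X]$. The two metrics of a quasi-transitive pair are comparable, so they give the same notion of divergence.

Paths are self-avoiding, and are often identified with their vertex-sets. A \emph{ray} is a singly-infinite path. Sets $X$, $Y$ \emph{touch} if $d(X,Y)\le1$. A path is \emph{\nst} if only its consecutive vertices are adjacent. A shortest path in an induced subgraph is \nst. By compactness, every infinite connected set contains a \nst\ ray, and $G$ contains a doubly-infinite geodesic.

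\subsection{Percolation}
A configuration is a set $\om\subseteq V$ of \emph{open} vertices, and its \emph{clusters} are the components of $G[\om]$. Let $\PP_p$ be product measure with density $p$, let $\pc=\pc(G)$, and let $\chi(p)$ be the maximum over $x$ of the mean size of the cluster of $x$. For the Harris and BK inequalities and Russo's formula, see \cite{GP}. Since $G$ is one-ended it has superlinear growth, whence $0<\pc<1$ by \cite[Thm 1.3]{DGRSY}. By \cite{AV},
\begin{equation}\label{eq:chi}
\chi(q)<\oo,\qquad q<\pc.
\end{equation}

\begin{proposition}\label{prop:crit}
If $G$ has exponential growth, all clusters are $\PP_{\pc}$-a.s.\ finite.
\end{proposition}

This is the site version of a theorem of Hutchcroft \cite{Hut}. As \cite{Hut} concerns bond percolation, a proof is included in Section \ref{sec:7}. It is not needed for $\ZZ^d$.

The following property of product measures is called \emph{finite energy}. If every configuration in an event $B$ can be altered on a fixed finite set $K$ so as to lie in $B'$, then $\PP(B)\le c^{-|K|}\PP(B')$, where $c$ is the least probability of a state of a single vertex.

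\subsection{Enhancements}\label{ssec:enh}
An \emph{enhancement} $\sE$ of range $r_0\ge1$ assigns to each $v\in V$ and $\om\subseteq V$ a graph $\sE_v(\om)$ whose vertices lie in $\La_{r_0}(v)$. Its edges need not be edges of $G$. We require that $\sE_v(\om)$ depend on $\om$ only through $\om\cap\La_{r_0}(v)$, and that $\sE_{gv}(g\om)=g\sE_v(\om)$ for $g\in\Gamma$. It is \emph{monotone} if $\sE_v(\om)\subseteq\sE_v(\om')$ whenever $\om\subseteq\om'$.

Given a set $\al\subseteq V$ of \emph{activated} vertices, let $G(\om,\al)$ be the union of $G[\om]$ and the $\sE_v(\om)$, $v\in\al$, together with all edges of $G$ between vertices of this union. Under $\PP_{p,s}$, the sets $\om$ and $\al$ are independent with laws $\PP_p$ and $\PP_s$. Fix any $o\in V$, and let $\theta(p,s)$ be the probability that $o$ lies in an infinite component of $G(\om,\al)$.

\begin{definition}\label{def:ess}
The enhancement is \emph{essential} if there exist $\om\subseteq V$, a finite $S\subseteq V$, and two rays of $G[\om]$ that lie in different clusters of $\om$ but in the same component of $G(\om,S)$. It is \emph{strongly essential} if the rays can be chosen to diverge.
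\end{definition}

In \cite{AG,BBR}, `essential' means that for some $\om$ and $v$ there is a doubly-infinite path in $G(\om,\{v\})$ but none in $G[\om]$. Two tails of such a path lie in different clusters of $\om$, so this implies essentiality in our sense.

\section{The role of divergence}\label{sec:3}

\begin{definition}\label{def:tame}
A \emph{frame} consists of three pairwise non-touching connected sets, and three further vertices each of which has a neighbour in each of the sets. A graph is \emph{tame} if either it has no frame or it is $\ZZ^d$ for some $d\ge2$.
\end{definition}

A frame gives a $K_{3,3}$ minor and an induced $K_{1,3}$, so planar graphs and line graphs are tame. So is a matching graph $G_*$. To see this, put a new site in each face of $G$ and join it to the vertices of that face, obtaining a planar graph. Given a frame of $G_*$, add to each of its three sets the sites of the faces it meets. No face meets two of the sets, so we obtain a $K_{3,3}$ minor of a planar graph, a contradiction.

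The next theorem is proved in Section \ref{sec:6}.

\begin{theorem}\label{thm:sep}
Let $G$ be tame, let $\pi_1$, $\pi_2$ be non-touching, \nst\ rays, and let $F\subset V$ be finite. There exist diverging, non-touching, \nst\ rays $\pi_1'$, $\pi_2'$ such that $\pi_i$ and $\pi_i'$ share a non-empty initial segment, after which neither meets $F$.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor} (assuming Theorems \ref{thm:main}, \ref{thm:enh}, and \ref{thm:sep})]
(a) Let $(x_i)$ be a doubly-infinite, \nst\ path of $H$ with $\langle x_0,x_1\rangle$ new. Apply Theorem \ref{thm:sep} in $H$ to the rays $(x_{-1},x_{-2},\dots)$ and $(x_2,x_3,\dots)$, with $F$ the set of vertices that touch $\{x_0,x_1\}$ in $H$. The resulting rays, together with $x_0$ and $x_1$, form a divergent, \nst\ path.

(b) Take $\om$, $S$, and rays $\pi_1$, $\pi_2$ as in Definition \ref{def:ess}. We may assume the rays \nst. Let $F_0$ be a finite set containing $\La_{r_0}(S)$ and a path of $G(\om,S)$ between their initial vertices. Apply Theorem \ref{thm:sep} with $F=\La_1(F_0)$, and let $\om'=(\om\cap F_0)\cup\pi_1'\cup\pi_2'$. Since $\om'$ and $\om$ agree on $F_0$, the new rays are joined in $G(\om',S)$. A shortest path of $G[\om']$ between them would have its interior in $\om\cap F_0$ and its ends in $F$, and would therefore join $\pi_1$ to $\pi_2$ in $G[\om]$. No such path exists, so $\sE$ is strongly essential.
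\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
(a) Let $e=(1,0)$. For each $x\in\ZZ^2$, take five vertices $w_x$, $u_x$, $v_x$, $a_x$, $b_x$. In $G$, the $w_x$ form a square lattice, and there are edges
$$
\langle u_x,u_{x+e}\rangle,\quad \langle v_x,v_{x+e}\rangle,\quad \langle a_x,u_x\rangle,\quad \langle b_x,v_x\rangle.
$$
In addition, each of $w_x$, $a_{x+e}$, $b_{x+e}$ is joined to both $u_x$ and $v_x$. The new edges of $H$ are the $\langle a_x,b_x\rangle$. The path
$$
\pi_x=(\dots,u_{x+2e},u_{x+e},u_x,a_x,b_x,v_x,v_{x+e},v_{x+2e},\dots)
$$
is \nst\ in $H$.

Suppose a \nst\ path $\pi$ of $H$ includes $\langle a_x,b_x\rangle$ and at least $j$ further vertices on each side. We claim that it follows $\pi_x$ for $j$ steps on each side. The only neighbour of $a_x$ that does not touch $b_x$ is $u_x$, so the first step is forced on this side, and likewise on the other. Suppose the two sides have reached $u_y$ and $v_y$. The neighbours of $u_y$ not adjacent to $v_y$ are $u_{y+e}$, $u_{y-e}$, and $a_y$. Each of the last two either is already on $\pi$ or is adjacent to an earlier vertex. Hence $\pi$ continues to $u_{y+e}$, and likewise to $v_{y+e}$.

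It follows that the part of a \nst\ ray preceding a new edge lies in some $\pi_x$, and contains no other new edge. Such a ray has therefore at most one new edge. Thus $H[\om]$ has an infinite component only if $G[\om]$ has one.

(b) Form $G'$ from $H$ by subdividing each new edge with a vertex $m_x$, and let activation of $m_x$ open $m_x$. The configuration consisting of the vertices of $\pi_x$ shows that this enhancement is essential. By the argument above, a \nst\ ray of $G'$ includes at most one $m_x$ other than its initial vertex. The enhancement can therefore never turn a configuration without an infinite cluster into one with an infinite cluster.
\end{proof}

\section{Three lemmas}\label{sec:4}

\subsection{Linking}
We use the following result of Albrechtsen, Huynh, Jacobs, Knappe, and Wollan, found independently by Georgakopoulos and Papasoglu.

\begin{theorem}[{\cite[Thm 1]{AHJKW}}]\label{thm:menger}
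There is an absolute constant $\kappa\ge1$ such that, for any finite graph and sets $X$, $Y$ of its vertices, either there exist two non-touching, \nst\ paths from $X$ to $Y$, or some ball of radius $\kappa$ meets every path from $X$ to $Y$.
\end{theorem}

For $w\in V$, let $U_w$ be the infinite component of $V\sm\La_\kappa(w)$. By quasi-transitivity there is an integer $\psi\ge\kappa$ such that, for all $w$, the ball $\La_\psi(w)$ contains both $V\sm U_w$ and a connected subset of $U_w$ that includes every vertex of $U_w$ adjacent to $\La_\kappa(w)$. Any path with endpoints outside $\La_\psi(w)$ can then be diverted, within $\La_\psi(w)$, so as to avoid $\La_\kappa(w)$. Set
$$
\ell=2\psi,\qquad k=3\ell+2.
$$

\begin{lemma}\label{lem:link}
Let $U$ be a finite connected set, and let $P_1$, $P_2$, $Q_1$, $Q_2$ be paths to $U$ from $x_1$, $x_2$, $y_1$, $y_2$, respectively, with $d(P_1,P_2)>\ell$ and $d(Q_1,Q_2)>\ell$. Then
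$$
W=P_1\cup P_2\cup Q_1\cup Q_2\cup\La_\ell(U)
$$
contains two non-touching, \nst\ paths from $\{x_1,x_2\}$ to $\{y_1,y_2\}$.
\end{lemma}

\begin{proof}
Let $w\in W$. The ball $\La_\psi(w)$ misses some $P_i$ and some $Q_j$. Take a path from $x_i$ to $y_j$ in $P_i\cup U\cup Q_j$. If it meets $\La_\kappa(w)$, it does so in $U$. In that case $\La_\psi(w)\subseteq W$, and the path can be diverted within $W$ to avoid $\La_\kappa(w)$. Balls of $G[W]$ are contained in those of $G$, so Theorem \ref{thm:menger} applied to $G[W]$ gives the claim.
\end{proof}

\subsection{Inserting an enhancement}

\begin{lemma}\label{lem:ins}
Let $\sE$ be strongly essential. The following holds for all large $r$. If $d(x,a)=d(x,b)=r$ and $d(a,b)>k$, there exist $\xi\subseteq\La_{r-1}(x)$ and $S$ with $\La_{r_0}(S)\subseteq\La_{r-1}(x)$, such that $a$ and $b$ are joined in $G(\xi\cup\{a,b\},S)$ but not in $G[\xi\cup\{a,b\}]$.
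\end{lemma}

\begin{proof}
By quasi-transitivity we may fix $x$. Take $\om$, $S$, and diverging, \nst\ rays $\pi_1$, $\pi_2$ as in Definition \ref{def:ess}. Let $F$ be a finite set containing $\La_{r_0}(S)$ and a path of $G(\om,S)$ between the initial vertices of the rays. Choose $y_i\in\pi_i$ such that the tails starting at $y_1$ and $y_2$ are more than $\ell$ apart and do not touch $F$. Let $Z$ be the union of $F$ and the parts of the $\pi_i$ strictly before the $y_i$.

Choose $m$ with $\La_{\ell+1}(Z)\subseteq\La_m(x)$, and let $U_\oo$ be the infinite component of $V\sm\La_m(x)$. Let $Q_i$ be the part of $\pi_i$ from $y_i$ to its first vertex in $U_\oo$. Take $r$ so large that $\La_{r-\ell-2}(x)$ contains $V\sm U_\oo$, the $Q_i$, and a connected subset of $U_\oo$ that includes all vertices of $U_\oo$ at distance $m+1$ from $x$. By following geodesics towards $x$, we see that $U=U_\oo\cap\La_{r-\ell-1}(x)$ is connected.

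Let $P_1$, $P_2$ be the first $\ell+1$ steps of geodesics to $x$ from $a$ and $b$. They lie in $U_\oo$, end in $U$, and are more than $\ell$ apart. Lemma \ref{lem:link} provides two non-touching paths from $\{a,b\}$ to $\{y_1,y_2\}$ in a set $W\subseteq\La_{r-1}(x)\cup\{a,b\}$. This $W$ is disjoint from $Z$, and the only edges between $W$ and $Z$ are those by which the $\pi_i$ arrive at the $y_i$.

Let $\xi$ be the union of $\om\cap Z$ and the two paths, with $a$ and $b$ removed. A connection from $a$ to $b$ in $G[\xi\cup\{a,b\}]$ would join $\pi_1$ to $\pi_2$ within $\om\cap Z$, which is impossible. Since $\xi$ and $\om$ agree on $F$, there is a connection in $G(\xi\cup\{a,b\},S)$.
\end{proof}

\subsection{Chains of large clusters}
Fix $r\ge1$. Given $M$ and $L$, call a vertex \emph{large} if it lies in a cluster with at least $M$ vertices. A \emph{chain} from $y$ to $u$ is a sequence $y=y_0,y_1,\dots,y_L=u$ of large vertices with $d(y_{t-1},y_t)\le r$ for all $t$. Let $\Ch(y,u)$ be the increasing event that such a chain exists. The function
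$$
\Sigma_{L,M}(p)=\max_y\sum_u\PP_p(\Ch(y,u))
$$
is continuous in $p$, being the maximum of finitely many polynomials.

\begin{lemma}\label{lem:chain}
For $\eps>0$, there exists $M$ such that $\Sigma_{L,M}(\pc)\le e^{\eps L}$ for all large $L$.
\end{lemma}

\begin{proof}
Since $\Sigma_{L,M}\le\beta_{rL}$, we may assume that $G$ has exponential growth. Fix $y$, let $p=\pc$, and let $\mu,\de\in(0,\frac12)$. Write $d_\om$ for distance in $G[\om]$.

Call a chain \emph{scattered} if more than $\de L$ of its terms are pairwise at $d_\om$-distance at least $2M$ (possibly infinite). The events that these terms are large occur disjointly. By the BK inequality, the mean number of scattered chains from $y$ is at most
$$
\beta_r^L\,2^{L+1}\Bigl(\max_z\PP_{\pc}(z\text{ is large})\Bigr)^{\de L}.
$$
By Proposition \ref{prop:crit}, we may choose $M=M(\de)$ so that this is at most $1$ for all $L\ge1$.

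Now \emph{mark} each vertex independently with probability $\mu$, and fix an ordering of all sequences of vertices. Let $\Ch'(u)$ be the event that there is a chain from $y$ to $u$ with no marked term, and that the first such chain is not scattered. Then
\begin{equation}\label{eq:ch1}
\sum_u\PP(\Ch(y,u))\le 1+(1-\mu)^{-L-1}\sum_u\PP(\Ch'(u)).
\end{equation}

Suppose $\Ch'(u)$ occurs, with first unmarked chain $(y_t)$. A maximal family of terms pairwise at $d_\om$-distance at least $2M$ has at most $\de L$ members. Hence the terms fall into at most $\de L$ classes, each of $d_\om$-diameter less than $4M$. The steps of the chain make the set of classes into a connected graph. A path in this graph from the class of $y$ to that of $u$ uses a set $J\subseteq\{1,\dots,L\}$ of at most $\de L$ steps. Let $K$ be a union of geodesics of $G$ from $y_{t-1}$ to $y_t$, one for each $t\in J$, and let $\sL$ be the set of large vertices.

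We open and mark every vertex of $K\sm\sL$, and close every vertex of $\La_1(K)\sm(K\cup\sL)$. The set of large vertices becomes exactly $\sL\cup K$. The set of \emph{unmarked} large vertices is thus unchanged, and so is the first unmarked chain. Moreover, $y$ and $u$ are now joined by an open path with at most $N=(4M+r)L$ vertices. Denote this last event by $B(u)$.

The alterations lie within $\bigcup_{t\in J}\La_{r+1}(y_t)$. Apply finite energy for each given $(y_t)$ and $J$, and sum. Since the first unmarked chain is preserved, we obtain
\begin{equation}\label{eq:ch2}
\PP(\Ch'(u))\le c^{-\beta_{r+1}\de L}\sum_{j\le\de L}\binom Lj\,\PP_{\pc}(B(u)),
\end{equation}
where $c=\mu\min\{\pc,1-\pc\}$. Finally let $q<\pc$. By retaining each open vertex with probability $q/\pc$, we find that
\begin{equation}\label{eq:ch3}
\sum_u\PP_{\pc}(B(u))\le(\pc/q)^N\chi(q).
\end{equation}
Choose $\mu$, then $\de$ (and hence $M$), and then $q$, in such a way that each of \eqref{eq:ch1}--\eqref{eq:ch3} contributes an exponential rate less than $\eps/4$. The claim follows by \eqref{eq:chi}.
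\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:enh}}\label{sec:5}

\begin{proof}[Proof of Theorem \ref{thm:main} (assuming Theorem \ref{thm:enh})]
Let $\sE_v(\om)$ comprise the edges of $H$ at $v$ that have both ends in $\om$. This enhancement is monotone, and $G(\om,V)=H[\om]$. It suffices to show that $\sE$ is strongly essential if and only if $H$ has a path as in the theorem.

Let $(x_i)$ be such a path, with $\langle x_0,x_1\rangle$ new. The sets $\{x_i:i\le0\}$ and $\{x_i:i\ge1\}$ do not touch in $G$. For each $i$ with $|i|\ge N$, add to the appropriate set a geodesic of $G$ from $x_i$ to $x_{i+1}$. These geodesics have bounded length, so the enlarged sets diverge, and for large $N$ they do not touch in $G$. Each contains a ray of $G$. Taking $\om$ to be their union, we see that $\sE$ is strongly essential.

Conversely, take $\om$ and diverging rays $\pi_1$, $\pi_2$ as in Definition \ref{def:ess}. Let $\om'$ be the union of the rays and a finite path of $H[\om]$ between them. Let $F\subset\om'$ be a finite set containing this path and the ends of all edges of $H$ between the rays. For large $n$, take a shortest path of $H[\om']$ between the $n$th vertices of the rays. It lies in $\pi_1$ before its first visit to $F$, and in $\pi_2$ after its last, and the section in between has bounded length. A subsequential limit is a doubly-infinite, \nst\ path of $H$ with one tail in each ray. It is divergent, and it has a new edge because the rays are not joined in $G[\om]$.
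\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:enh}(b)]
Let $\sE$ be monotone, and suppose $\theta(p,1)>0$ for some $p<\pc$. We show that $\sE$ is strongly essential. Let $(z_i)$ be a doubly-infinite geodesic, and $K$ a path from $o$ to $z_0$. Put $Z_m^\pm=\{z_{\pm i}:i\ge m\}$ and $W^\pm=K\cup Z_0^\pm$. For $X\subseteq V$, let $[X]$ be the union of $X$ and all clusters that touch it.

By \eqref{eq:chi} and the Borel--Cantelli lemma, a.s.\ all clusters are finite and $[z_i]\subseteq\La_{|i|/4}(z_i)$ for all large $|i|$. Fix such an $\om$ for which $o$ is in an infinite component of $G(\om,V)$. For large $m$,
$$
d([Z_m^+],[W^-])\ge3,\qquad d([Z_m^-],[W^+])\ge3.
$$
The set $X=[K\cup\{z_i:|i|\le m\}]$ is finite. Hence the infinite component of $V\sm\La_1(X)$ contains a vertex $y$ that is joined to $o$ in $G(\om,V)$. Within this infinite component, take a path $Q$ from $y$, stopped when it first touches $[Z_m^+]\cup[Z_m^-]$. By symmetry, we may suppose it touches $[Z_m^+]$. Then $Q$ does not touch $[W^-]$, which is a subset of $X\cup[Z_m^-]$.

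In the configuration $\om'=\om\cup W^-\cup Q\cup Z_m^+$, the set $[W^-]$ is a cluster containing $o$ and $Z_m^-$, while $y$ and $Z_m^+$ lie together in another cluster. By monotonicity, $o$ and $y$ are joined in $G(\om',S)$ for some finite $S$. The rays $Z_m^\pm$ diverge, as required.
\end{proof}

For the rest of this section, $\sE$ is strongly essential. Let $Y=V\sm\La_n(o)$, let $A$ be the event that $G(\om,\al)$ has a path from $o$ to $Y$, and let $\theta_n(p,s)=\PP_{p,s}(A)$. The event $A$ depends on finitely many vertices and is increasing in $\al$, and $\theta_n\to\theta$ as $n\to\oo$.

\begin{proposition}\label{prop:diff}
There is a closed interval $I\subset(0,1)$, with $\pc$ in its interior, such that the following holds. For $s_0\in(0,\frac12)$ there exists $C\in(0,\oo)$ such that
$$
\frac{\pd\theta_n}{\pd p}\le C\left(\frac{\pd\theta_n}{\pd s}+\theta_n\right),\qquad n\ge1,\ p\in I,\ s\in[s_0,1-s_0].
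$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:enh}(a) (assuming Proposition \ref{prop:diff})]
Take $s_0=s/4$, and choose $\eps>0$ with $C\eps\le s/4$ and $[\pc-\eps,\pc+\eps]\subseteq I$. Let $p\in(\pc-\eps,\pc]$. The function $t\mapsto e^{Ct}\theta_n(p+\eps-t,s_0+Ct)$ is non-decreasing on $[0,\eps]$. Using monotonicity in $s$, and letting $n\to\oo$, we obtain
$$
\theta(p,s)\ge e^{-C\eps}\theta(p+\eps,0)>0.
$$
For $p>\pc$ the claim is trivial.
\end{proof}

We turn to Proposition \ref{prop:diff}, and begin by fixing constants. Take $r>2k+2$ such that Lemma \ref{lem:ins} holds, and let $\eta=\frac12(1-\pc)^{\beta_k}$. By Lemma \ref{lem:chain} and continuity, we may choose $M$, then $L\ge M$, and then $I$, such that
\begin{equation}\label{eq:const}
(1-p)^{\beta_k}\ge\eta,\qquad \beta_k\beta_{k+1}\beta_r(1-\eta)^L\,\Sigma_{L,M}(p)\le\tfrac12,\qquad p\in I.
\end{equation}
Let $R=(L+3)r+M+r_0$. Henceforth $\PP=\PP_{p,s}$ with $p\in I$ and $s\in[s_0,1-s_0]$, and $C$ denotes constants that do not depend on $n$, $p$, $s$, or the vertex $x$.

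Call $v$ \emph{$s$-pivotal} if $(\om,\al\cup\{v\})\in A$ and $(\om,\al\sm\{v\})\notin A$. For $x\in V$, let
$$
T_x=\bigl\{(\om,\al)\notin A,\ (\om\cup\La_k(x),\al)\in A\bigr\}.
$$
Let $E_x$ be the event that some alteration of $(\om,\al)$ within $\La_{4R}(x)$ makes some vertex of $\La_{4R}(x)$ $s$-pivotal. It depends only on the states outside that ball. By finite energy and Russo's formula,
\begin{equation}\label{eq:E}
\sum_x\PP(E_x)\le C\,\frac{\pd\theta_n}{\pd s}.
\end{equation}

Write $G^x(\om)=G(\om,\al\sm\La_{4R}(x))$. We shall use two observations repeatedly.
\begin{itemize}
\item[(i)] Off $E_x$, the occurrence of $A$ does not depend on $\al\cap\La_{4R}(x)$, and this remains so after any alteration within $\La_{4R}(x)$. We may therefore test for $A$ in $G^x$.
\item[(ii)] A vertex of $\La_{3R}(x)$ belongs to $G^x(\om)$ if and only if it is open. Its edges in $G^x(\om)$ are edges of $G$, and its state has no effect on the rest of $G^x(\om)$.
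\end{itemize}
Let $V_n=\{x:d(x,o)>R,\ d(x,Y)>R\}$.

\begin{lemma}\label{lem:bdy}
We have $\sum_{x\notin V_n}\PP(T_x\sm E_x)\le C\theta_n$.
\end{lemma}

\begin{lemma}\label{lem:bulk}
We have $\sum_{x\in V_n}\PP(T_x\sm E_x)\le\frac12\sum_{x\in V}\PP(T_x)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:diff} (assuming Lemmas \ref{lem:bdy} and \ref{lem:bulk})]
By Russo's formula,
$$
\frac{\pd\theta_n}{\pd p}\le\frac1{1-p}\sum_x\PP\bigl((\om,\al)\notin A,\ (\om\cup\{x\},\al)\in A\bigr).
$$
By (i) and (ii), the event on the right is contained in $T_x\cup E_x$. The sum $\sum_x\PP(T_x)$ is finite, and by the two lemmas it is at most $2\sum_x\PP(E_x)+2C\theta_n$. Now apply \eqref{eq:E}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bdy}]
There are at most $\beta_R$ vertices $x$ with $d(x,o)\le R$, and for each of them $\PP(T_x)\le C\theta_n$ by finite energy.

Suppose $d(x,Y)\le R<d(x,o)$ and $T_x\sm E_x$ occurs. The component $K$ of $o$ in $G^x(\om)$ misses $Y$ and contains some $u\in\La_{k+1}(x)$. Let $Q$ be a shortest path of $G$ from $u$ to $Y$, and note that $\La_1(Q)\subseteq\La_{3R}(x)$. Deactivate $\La_{4R}(x)$, open $Q$, and close $\La_1(Q)\sm(K\cup Q)$. The component of $o$ becomes $K\cup Q$, which meets $Y$ in a single vertex. Therefore
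$$
\PP(T_x\sm E_x)\le C\sum_{y\in Y\cap\La_{3R}(x)}\PP(B_y),
$$
where $B_y$ is the event that the component of $o$ meets $Y$ exactly in $y$. The $B_y$ are disjoint subsets of $A$, and the claim follows on summing over $x$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bulk}]
Fix $x\in V_n$ and let $D=\La_R(x)$. Condition on $\al$ and $\om\sm D$, taking values for which $E_x$ fails, and write $\bP$ for the conditional measure. Under $\bP$, the set $\om\cap D$ has product law, and $G^x(\om)$ is the subgraph of a fixed graph obtained by deleting the closed vertices of $D$. Call a vertex \emph{red} if it is joined to $o$ in $G^x(\om)$, and \emph{green} if it is joined to $Y$. The event $A$ fails if and only if no vertex has both colours.

\smallskip\noindent
{\bf Stage I: canonical paths.}
Give the vertices fixed weights in $[1,2]$ that are linearly independent over the rationals. For red $u$, let $\rho_u$ be the path of $G^x(\om)$ from $o$ to $u$ of least total weight. For green $w$, let $\gamma_w$ be the lightest path from $Y$ to $w$. Lightest paths have no chords, and are therefore unique. It follows that $\rho_a$ is an initial segment of $\rho_u$ if $a\in\rho_u$, and similarly for the $\gamma_w$.

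Let $N_{u,w}$ be the event that $A$ fails, $u$ is red, and $w$ is green. For any possible values $\rho$, $\gamma$, the event $N_{u,w}\cap\{\rho_u=\rho,\,\gamma_w=\gamma\}$ asserts that $\rho$ and $\gamma$ are present, that no lighter alternative is present, and that $A$ fails. The last two conditions are decreasing in $\om\cap D$. By the Harris inequality, for any increasing event $B$,
\begin{equation}\label{eq:harris}
\bP\bigl((\om\cap D)\sm(\rho\cup\gamma)\in B\bigm| N_{u,w},\ \rho_u=\rho,\ \gamma_w=\gamma\bigr)\le\PP_p(B).
\end{equation}

\smallskip\noindent
{\bf Stage II: the hairpin.}
Suppose $T_x$ occurs. Then $N_{u,w}$ occurs for some $u,w\in\La_{k+1}(x)$. Set $a_0=u$ and, for $0\le t\le L$, let $a_{t+1}$ be the first vertex of $\rho_u$ in $\La_r(a_t)$. All these balls lie in $D$, and $o\notin D$. Hence $d(a_t,a_{t+1})=r$, the vertex $a_{t+1}$ precedes $a_t$ on $\rho_u$, and $d(a_t,a_{t'})\ge r$ for $t\ne t'$. Note that the $a_t$ are determined by $\rho_u$.

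Set $b_0=w$, so that $d(a_0,b_0)<r$. Suppose $t\le L$ and we have found $b_t\in\gamma_w$ with $d(a_t,b_t)<r$. Let $b_{t+1}$ be the first vertex of $\gamma_w$ in $\La_r(a_t)$. It is at distance $r$ from $a_t$, and it strictly precedes $b_t$. We claim that
\begin{equation}\label{eq:close}
d(a_{t+1},b_{t+1})\le k,
\end{equation}
which allows the construction to continue.

If \eqref{eq:close} fails, take $\xi$ and $S$ from Lemma \ref{lem:ins} for the centre $a_t$ and the pair $a_{t+1}$, $b_{t+1}$. Form $\om'$ by replacing $\om\cap\La_r(a_t)$ with $\xi\cup\{a_{t+1},b_{t+1}\}$. A path of $G^x(\om')$ from $o$ to $Y$ must use $\xi$, since $A$ failed before. It must enter and leave $\xi$ through $a_{t+1}$ and $b_{t+1}$, and these are not joined within $\xi$. So there is no such path. On activating $S$, however, $\rho_{a_{t+1}}$ is joined to $\gamma_{b_{t+1}}$, and $A$ occurs. This contradicts (i), and \eqref{eq:close} is proved.

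\smallskip\noindent
{\bf Stage III: the cost of the green path.}
For $u\in\La_{k+1}(x)$, $a\in\La_{(L+2)r}(x)$, and $b\in\La_k(a)$, let
$$
B(u,a,b)=N_{u,b}\cap\{a_{L+1}=a\},
$$
where $a_{L+1}$ is computed from $\rho_u$. By Stage II, if $T_x$ occurs then so does some $B(u,a,b)$, with $b=b_{L+1}$. In addition, each of the balls $\La_k(a_t)$, $1\le t\le L$, contains an open vertex outside $\rho_u\cup\gamma_b$, namely $b_t$. These $L$ balls are disjoint. Under $\PP_p$, they all contain open vertices with probability at most $(1-\eta)^L$. By \eqref{eq:harris}, applied to $\rho_u$ and $\gamma_b$,
\begin{equation}\label{eq:green}
\bP(T_x)\le(1-\eta)^L\sum_{u,a,b}\bP(B(u,a,b)).
\end{equation}

\smallskip\noindent
{\bf Stage IV: the position of the tip.}
On $B(u,a,b)$, the event $N_{a,b}$ occurs. The part of $\rho_u$ after $a$ is disjoint from $\rho_a\cup\gamma_b$, and includes the $L+1>M$ vertices $a_L,\dots,a_0$. Each of these lies on a subpath of this part having $M$ vertices. By the choice of $R$, such a subpath is an open path of $G$ inside $D$. Thus $a_L,\dots,a_0$ is a chain in the configuration $(\om\cap D)\sm(\rho_a\cup\gamma_b)$. By \eqref{eq:harris}, applied to $\rho_a$ and $\gamma_b$,
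\begin{equation}\label{eq:red}
\bP(B(u,a,b))\le\bP(N_{a,b})\sum_{y\in\La_r(a)}\PP_p(\Ch(y,u)).
\end{equation}
Since $b\in\La_k(a)\subseteq D$, opening $\La_k(a)$ joins $a$ to $b$. By (i), therefore, $\bP(N_{a,b})\le\bP(T_a)$.

We combine \eqref{eq:green} and \eqref{eq:red}, sum over $b$, and average over the conditioning, to obtain
$$
\PP(T_x\sm E_x)\le\beta_k(1-\eta)^L\sum_{a\in V}\PP(T_a)\sum_{y\in\La_r(a)}\ \sum_{u\in\La_{k+1}(x)}\PP_p(\Ch(y,u)).
$$
On summing over $x\in V_n$, each $u$ is counted at most $\beta_{k+1}$ times. The lemma follows by \eqref{eq:const}.
\end{proof}

\section{Separating two rays}\label{sec:6}

For $U\subseteq V$, let $\pd U$ be the set of vertices of $U$ with a neighbour outside $U$.

\begin{lemma}\label{lem:cut}
Let $U_n$ be connected sets whose complements are finite and connected. If $|V\sm U_n|\to\oo$, then $|\pd U_n|\to\oo$.
\end{lemma}

\begin{proof}
Suppose not. After applying automorphisms and passing to a subsequence, we may assume that $|\pd U_n|$ is bounded, that each $\pd U_n$ contains a fixed vertex $x$, and that $U_n$ converges pointwise to some $U$. Each sphere about $x$ of positive radius meets both $U_n$ and its complement when $n$ is large. Hence $U$ and $V\sm U$ are both infinite, while $\pd U$ is finite. This contradicts one-endedness.
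\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
Let $\pi_i^0$ be a non-empty initial segment of $\pi_i$ containing $\pi_i\cap F$.

Suppose first that $G=\ZZ^d$. Take a cube with $F\cup\pi_1^0\cup\pi_2^0$ in its interior. Stop each ray at its first vertex on the boundary of the cube, and choose an outward coordinate direction there. If the two directions differ, continue straight along them. If they agree, take two steps in that direction, and then move the rays away from each other along a coordinate in which their tips differ. The resulting rays are as required.

Suppose now that $G$ has no frame. Let $F_1$ be a ball containing $F\cup\pi_1^0\cup\pi_2^0$, and let $N$ be large. By one-endedness, the rays are joined by a path $Q$ that touches neither $F$ nor the first $N$ vertices of either ray. Let $\nu=(\nu_0,\dots,\nu_J)$ be a shortest path of $G[\pi_1\cup\pi_2\cup Q]$ from the start of $\pi_1$ to that of $\pi_2$. It is \nst, it follows $\pi_1$ for its first $N$ vertices and $\pi_2$ for its last $N$, and it meets $F$ only in $\pi_1^0\cup\pi_2^0$.

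Let $K=\nu\cup F_1$ and $m=\ell+2$, and let $U$ be the infinite component of $\{y:d(y,K)\ge m\}$. Its complement is finite and connected, and contains $\nu$. By Lemma \ref{lem:cut}, for large $N$ there exist $u_1,\dots,u_4\in\pd U$ that are more than $2m+\ell$ from one another and from $F_1$. Let $P_i$ be a shortest path from $u_i$ to $K$ with its last vertex removed, and let $q_i$ be the final vertex of $P_i$. The $P_i$ are pairwise more than $\ell$ apart, as are the sets $\La_1(q_i)$, and the latter miss $F_1$. Let $f_i$ and $g_i$ be the least and greatest indices of neighbours of $q_i$ on $\nu$, and relabel so that $f_1<f_2<f_3<f_4$.

If $g_1>g_2>g_3>g_4$, then $f_3<f_4<g_3$, and the three sets
$$
\{\nu_0,\dots,\nu_{f_3}\},\qquad\{\nu_{g_3},\dots,\nu_J\},\qquad U\cup\bigcup_{i\le3}(P_i\sm\{q_i\})
$$
form a frame with $q_1$, $q_2$, $q_3$. Hence there exist $i<j$ with $g_i<g_j$. The paths
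$$
\sigma_1=(\nu_0,\dots,\nu_{f_i},q_i),\qquad \sigma_2=(\nu_J,\dots,\nu_{g_j},q_j)
$$
are \nst\ and do not touch. They begin with $\pi_1^0$ and $\pi_2^0$, respectively, and thereafter avoid $F$.

Let $(z_t)$ be a doubly-infinite geodesic, and choose $t_0>\ell$ with $z_t\in U$ for $|t|\ge t_0$. Let $U'\subset U$ be a finite connected set containing $u_i$, $u_j$, and $z_{\pm t_0}$. Choose $t_1>t_0$ such that $\{z_t:|t|\ge t_1\}$ does not touch $\La_\ell(U')\cup P_i\cup P_j$. Apply Lemma \ref{lem:link} to $U'$, the paths $P_i$ and $P_j$, and the geodesic segments from $z_{\pm t_1}$ to $z_{\pm t_0}$. We obtain two non-touching, \nst\ paths from $\{q_i,q_j\}$ to $\{z_{t_1},z_{-t_1}\}$. They touch $K$ only at their first vertices, and $\{z_t:|t|>t_1\}$ only at their last. Concatenating $\sigma_1$ and $\sigma_2$ with these paths and with the tails of $(z_t)$ gives the required rays.
\end{proof}

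\section{Proof of Proposition \ref{prop:crit}}\label{sec:7}

No novelty is claimed for this section, which adapts to site percolation arguments from \cite{BLPS,BK,Hut,Tim}. The random layers are credited in \cite{Tim} to Lyons, Peres, and Schramm.

Let $O$ be a set of representatives of the orbits of the full automorphism group, and let $e^{h(x)}$ be the left Haar measure of the stabilizer of $x$. Automorphisms preserve differences of the \emph{height} $h$, so these differences are bounded along edges by some $\lambda>0$. The mass-transport principle \cite[Sect.\ 8.2]{LP} states that, for diagonally invariant $f\ge0$,
\begin{equation}\label{eq:mtp}
\sum_{o\in O}\sum_y f(o,y)=\sum_{o\in O}\sum_y f(y,o)e^{h(y)-h(o)}.
\end{equation}
Suppose there are infinite clusters at $p=\pc$.

\smallskip\noindent
{\bf Step 1: there are infinitely many.}
Let $g=\lim\beta_n^{1/n}>1$, and let $\tau_q(n)$ be the minimum of $\PP_q(x\lra y)$ over pairs with $d(x,y)\le n$. For $q<\pc$, the Harris inequality gives $\tau_q(n)^j|\La_{jn}(o)|\le\chi(q)$ for all $j$, whence $\tau_q(n)\le g^{-n}$. Letting $q\uparrow\pc$, we obtain $\tau_{\pc}(n)\le g^{-n}$. By the Harris inequality again, there cannot be a unique infinite cluster. The number of infinite clusters is a.s.\ $0$, $1$, or $\oo$ (see \cite[Chap.\ 7]{LP}), so it is infinite.

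\smallskip\noindent
{\bf Step 2: none is thin.}
Call an infinite cluster \emph{thin} if it has only finitely many vertices in each bounded range of heights. Suppose thin clusters exist. Then some automorphism shifts $h$, so that $h$ is unbounded above on every orbit.

Suppose that, with positive probability, some thin cluster has unbounded height above. On closing its vertices with $|h|\le\lambda$, we obtain with positive probability an infinite cluster on which $h\to+\oo$. Let each vertex of such a cluster spread unit mass over the cluster's lowest vertices. This contradicts \eqref{eq:mtp}.

Hence, for some $N$ and $o\in O$, the following event $B_o$ has positive probability: the cluster of $o$ is thin, and $o$ is one of at most $N$ highest vertices in it. Let $X_n(o)$ be the set of vertices with $h<h(o)-n$ that are adjacent to the cluster of $o$ in the region $\{h\ge h(o)-n\}$. Given the states in that region, $X_n(o)$ is entirely closed with probability $(1-\pc)^{|X_n(o)|}$. By L\'evy's zero--one law, $|X_n(o)|\to\oo$ a.s.\ on $B_o$.

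Say that $x$ \emph{climbs} if some open path from a neighbour of $x$ stays in $\{h\ge h(x)\}$ and reaches $\{h\ge h(x)+n\}$. Let $c_p(n)$ be the maximum over $x$ of the $\PP_p$-probability of this. Let $x$ send unit mass to $y$ if $B_y$ occurs and $x\in X_n(y)$. Then $x$ sends at most $\beta_1N$ in all, and sends nothing unless it climbs. By \eqref{eq:mtp} and Fatou's lemma,
\begin{equation}\label{eq:climb}
e^nc_{\pc}(n)\to\oo\qquad\text{as }n\to\oo.
\end{equation}

Choose $K$ such that every vertex is within distance $K$ of a vertex of each orbit that is at least as high. Let $q<\pc$, and let $Z$ be the set of vertices with $h\ge t$ in an orbit attaining $c_q(n)$, so that $\{h\ge t\}\subseteq\La_K(Z)$. Condition on the states outside $\La_K(Z)$. If $o$ lies in $\La_K(Z)$, or has an open path to a neighbour of that set outside it, we may continue inside $\La_K(Z)$ by a geodesic to $Z$ followed by a climb. By the Harris inequality,
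$$
\PP_q(o\lra\{h\ge t+n\})\ge q^{K+1}c_q(n)\,\PP_q(o\lra\{h\ge t\}).
$$
On the other hand, \eqref{eq:mtp} gives $\PP_q(o\lra\{h\ge h(o)+t\})\le|O|\chi(q)e^{-t}$. Therefore $q^{K+1}c_q(n)\le e^{-n}$. On letting $q\uparrow\pc$, we contradict \eqref{eq:climb}.

\smallskip\noindent
{\bf Step 3: a count of branch points.}
By Steps 1 and 2, there exist $m$ and $w>0$ such that, with positive probability, three clusters meet $\La_m(o)$ and each has infinitely many vertices with $|h-h(o)|\le w/3$. Partition $V$ into \emph{layers} according to the value of $\lfloor h/w+\zeta\rfloor$, where $\zeta$ is an independent uniform variable on $[0,1]$. This partition is invariant in law. For transports within layers, the weights in \eqref{eq:mtp} lie in $[e^{-w},e^w]$. Give the vertices also independent uniform labels.

Call $x$ a \emph{fork} if $\La_m(x)$ is open, $x$ has the least label in $\La_{2m}(x)$, and removing $\La_m(x)$ from its cluster leaves at least three components having infinitely many vertices in the layer of $x$. Call these components the \emph{branches} of $x$. By finite energy, $o$ is a fork with positive probability. Distinct forks have disjoint balls.

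Almost surely, each branch of a fork $x$ contains a fork in the layer of $x$. To see this, let a vertex send unit mass to a fork $x$ of its layer if it lies in a branch of $x$ having no fork of that layer. There is at most one such $x$ for each vertex, whereas a fork with such a branch would receive infinite mass.

Couple $\om_q\subseteq\om_{\pc}$ monotonically for $q<\pc$. Put two forks in the same \emph{class} if they share a layer and a cluster of $\om_q$; a fork outside $\om_q$ is a class by itself. Classes are finite. Call a fork \emph{good} if its class meets three of its branches. By the last paragraph, each fork is a.s.\ good once $q$ is close enough to $\pc$.

Given a class, contract the balls of its members in their cluster of $\om_{\pc}$, and take a finite subtree that contains the class and has all its leaves in the class. Good members have degree at least $3$ in this tree, so they are fewer than the other members. Let each good fork spread unit mass over the members of its class that are not good. By \eqref{eq:mtp},
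$$
\sum_{o\in O}\PP(o\text{ is a good fork})\le e^w\sum_{o\in O}\PP(o\text{ is a fork that is not good}).
$$
As $q\uparrow\pc$, the right side tends to $0$ and the left side has a positive limit. This contradiction completes the proof.\qed

\end{document}
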